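\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,tikz,hyperref}
\usepackage[text={6.5in,9in},centering,letterpaper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\bCP{\overline{\mathbb{CP}}{}^2}
\def\S{\mathcal{S}}
\def\A{\mathcal{A}}
\def\KhR{\operatorname{KhR}}
\def\Kh{\operatorname{Kh}}
\def\CH{\mathit{CH}}
\def\id{\operatorname{id}}
\def\one{\mathbf{1}}
\def\gl{\mathfrak{gl}}
\def\del{\partial}

\begin{document}

\title{Skein lasagna modules for Casson handles and exotic $\R^4$'s}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Khovanov skein lasagna module sees every stage of a Casson handle with positive double points. Attaching such handles to a fixed ribbon disk complement gives a smoothing $R_T$ of $\R^4$ for each rooted tree $T$. The top homological degree of its skein lasagna module is finite dimensional in each quantum degree. These dimensions determine $T$ among all trees when $T$ is spherically symmetric, and they change whenever $T$ is enlarged. This classifies the spherically symmetric positive Casson handles, and proves without gauge theory or Floer homology that $\R^4$ has continuum many smooth structures.
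\end{abstract}

\maketitle

\section{Introduction}

A Casson handle \cite{Casson} is an infinite tower of self-plumbed $2$-handles. It is encoded by a signed rooted tree: the vertices are the self-plumbed handles, and the edges leaving a vertex are its double points. Freedman \cite{Freedman} proved that every Casson handle is homeomorphic to an open $2$-handle, relative to its attaching region. The smooth failure of this statement is the source of the exotic $\R^4$'s that lie inside the standard one. A basic problem is to decide how much of the tree the smooth structure remembers.

Gompf \cite{Gompf84} distinguished countably many Casson handles by the number of double points needed in the first stage. Taubes \cite{Taubes} showed that $\R^4$ has uncountably many smoothings, and his work on instantons over periodic ends led to uncountably many Casson handles \cite{Gompf89} and to uncountably many exotic open subsets of $\R^4$ \cite{DF}. These proofs argue by contradiction and cardinality, and do not tell us which trees give different manifolds; see the discussion in \cite[Section 1.1]{EHL}. Explicit exotic examples were found by Bi\v{z}aca and Gompf \cite{Bizaca, BG}. More recently, Eli, Hom and Lidman \cite{EHL} used Gadgil's end Floer homology \cite{Gadgil} to separate a countable family of exotic $\R^4$'s, all built with the same Casson handle; see also \cite{EW}.

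Khovanov homology offers a combinatorial approach. Rasmussen's invariant \cite{Rasmussen}, together with Freedman's work, produces one exotic $\R^4$. Morrison, Walker and Wedrich \cite{MWW} extended Khovanov homology to a bigraded invariant of oriented $4$-manifolds, the \emph{skein lasagna module} $\S(W)=\bigoplus \S^{i,j}(W)$. Manolescu and Neithalath \cite{MN} described it for $2$-handlebodies, and asked whether it is finitely generated in each degree and whether it detects exotic smooth structures. Ren and Willis \cite{RW} showed that it distinguishes exotic knot traces and their interiors. It has since been applied to Mazur manifolds \cite{Nahm}, and it is the invariant behind an announced construction of exotic homotopy spheres (see \cite{AP} for an account; we do not use this). In another direction, Teng \cite{Teng} used Khovanov homology at infinity to detect exotic planes.

Our purpose is to show that the skein lasagna module can read off the stages of a Casson handle one after another. By a \emph{tree} we mean a rooted tree in which every vertex $v$ has a finite, positive number $a(v)$ of children. Let $\CH_T$ be the Casson handle with tree $T$ and all double points positive. In Section~\ref{sec:manifolds} we fix a ribbon disk complement $E\subset B^4$, with three $1$-handles and one $2$-handle, and we let $R_T$ be the interior of the result of attaching two copies of $\CH_T$ to $E$. Each $R_T$ is homeomorphic to $\R^4$ and embeds smoothly in $\R^4$. We call $T$ \emph{spherically symmetric} if $a(v)$ depends only on the distance from $v$ to the root. Such trees correspond to arbitrary sequences $(a_1,a_2,\dots)$ of positive integers.

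Our main theorem is the following.

\begin{theorem}\label{thm:main}
Let $T$ and $T'$ be trees. Suppose that $T$ is spherically symmetric, or that $T$ is a subtree of $T'$ with the same root. Then $R_T$ and $R_{T'}$ are diffeomorphic if and only if $T$ and $T'$ are isomorphic.
\end{theorem}

\begin{corollary}\label{cor:CH}
Under the same hypothesis, $\CH_T$ and $\CH_{T'}$ are diffeomorphic relative to their attaching regions if and only if $T$ and $T'$ are isomorphic.
\end{corollary}

Thus different sequences $(a_1,a_2,\dots)$ always give different Casson handles and different $\R^4$'s. Moreover, adding a positive double point anywhere in a positive Casson handle changes its diffeomorphism type. In particular, we obtain a proof of the uncountability theorems of \cite{Taubes, DF} that involves no analysis. Freedman's theorem enters only to identify the homeomorphism type.

Theorem~\ref{thm:main} follows from a statement about the invariant itself. We use rational coefficients, and write $-W$ for $W$ with the opposite orientation.

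\begin{theorem}\label{thm:invariant}
Let $T$ be any tree.

$(a)$ We have $\S^{i,j}(R_T)=0$ for $i>0$. Each $\S^{0,j}(R_T)$ is finite dimensional, and
$$p_T(q):=\sum_j \dim \S^{0,j}(R_T)\, q^j=1+q^2+(\text{higher terms}).$$

$(b)$ We have $\S(-R_T)\cong\Q$, in bidegree $(0,0)$.

$(c)$ If $T$ and $T'$ are as in Theorem~\ref{thm:main} and $p_T=p_{T'}$, then $T$ and $T'$ are isomorphic.
\end{theorem}

For a spherically symmetric tree, the $n$th stage first becomes visible in quantum degree
$$2+2\sum_{k=1}^n(2a_k-1),$$
where it contributes $2a_1\cdots a_{n-1}$ new dimensions.

The invariant also applies to end sums with mixed orientations. By contrast, the end Floer homology of $R\,\natural\,(-R)$ vanishes in both orientations for the manifolds $R$ of \cite[Theorem 1.4]{EHL}.

\begin{corollary}\label{cor:sums}
For spherically symmetric trees $T$ and $T'$, the oriented diffeomorphism type of the end sum $R_T\,\natural\,(-R_{T'})$ determines the ordered pair $(T,T')$.
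\end{corollary}

The proof of Theorem~\ref{thm:invariant} has three steps. First, we draw a Kirby diagram for $R_T$ in which all crossings lie in left-handed full twists. Second, we replace each $1$-handle by many further twists, and show by blowing up double points that this leaves homological degree zero unchanged. We can then apply the cabling formula of \cite{MN}. Third, we filter that formula by the number of strands on each handle, and find the lowest quantum degree of each layer by counting circles in a planar graph.

The use of the top homological degree of negatively twisted cables comes from \cite[Section 6]{MN} and \cite[Section 5.4]{RW}. Blowing up double points of Casson handles is a standard technique, used for instance in \cite{BG}. Our count was suggested by the role of incompressible surfaces in the Bar-Natan skein modules of Asaeda and Frohman \cite{AF}.

We do not distinguish all pairs of trees, and our calculation does not apply when the double points have both signs.

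\begin{question}
Does the diffeomorphism type of $\CH_T$ determine $T$ for every tree $T$?
\end{question}

\medskip
\textbf{Organization of the paper.} Section~\ref{sec:slm} collects the facts we need about skein lasagna modules. In Section~\ref{sec:manifolds} we construct $R_T$ and its approximations by $2$-handlebodies. Section~\ref{sec:twists} describes the top of the complex of a full twist, and Section~\ref{sec:top} uses this to study the approximations. In Section~\ref{sec:proofs} we return to $R_T$ and prove the results above.

\section{Skein lasagna modules}\label{sec:slm}

\subsection{Conventions for Khovanov homology}
We write $\KhR$ for the $\gl_2$ homology of framed oriented links, with coefficients in $\Q$. It is functorial with no sign ambiguity \cite{Blanchet, MWW}, and a cobordism $\Sigma$ induces a map of bidegree $(0,-\chi(\Sigma))$. All our links have writhe zero, so $\KhR^{i,j}(L)\cong\Kh^{i,-j}(\overline L)$. The unknot has homology $\A=\Q[X]/(X^2)$, with $1$ and $X$ in quantum degrees $-1$ and $1$. A cap sends $1\mapsto 0$ and $X\mapsto 1$.

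The symbols $t$ and $q$ denote upward shifts in the homological and quantum degrees. A \emph{flat tangle} is a crossingless one. We write $\one$ for the identity tangle, and $e_k$ for the tangle with a cup and a cap between positions $k$ and $k+1$. The complex of a left-handed crossing between strands $k$ and $k+1$ is
\begin{equation}\label{eq:crossing}
t^{-1/2}q^{1/2}\,\one\longrightarrow t^{1/2}q^{-1/2}\,e_k,
\end{equation}
and a negative curl is equivalent to the shift $t^{-1/2}q^{3/2}$.

Our link diagrams consist of disjoint planar curves with some full twists inserted. We orient the curves by the checkerboard rule, so that adjacent parallel strands have opposite orientations. All flat tangles and saddles below are then oriented. Constructions are carried out in the category of $\gl_2$ foams. By \cite{BHPW} this is equivalent to Bar-Natan's category of dotted cobordisms \cite{BN}, compatibly with the complexes of tangles, and we use the language of the latter.

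\subsection{Basic properties}
For an oriented $4$-manifold $W$, the module $\S(W)$ is spanned by \emph{lasagna fillings}. These are compact framed oriented surfaces in the complement of finitely many input balls, with a label in $\KhR$ of the link on each ball. The relations are isotopy, multilinearity, and evaluation inside a ball; see \cite[Section 5.2]{MWW}. This is the group denoted $\S^2_0(W;\emptyset;\Q)$ in \cite{MN}. It splits according to classes in $H_2(W)$, and we write $\S(W;0)$ for the summand of the zero class. Orientation preserving embeddings induce bigraded maps. If $W$ is open, $\S(W)$ is the direct limit over any compact exhaustion.

We need the following facts from \cite{MN}.
\begin{itemize}
\item $\S(B^4)=\S(S^4)=\Q$, spanned by the empty filling (Proposition 1.6).
\item Taking unions of fillings identifies $\S(W_1)\otimes\S(W_2)$ with $\S(W_1\natural W_2)$ and with $\S(W_1\#W_2)$ (Theorem 1.4 and Corollary 7.3).
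\item The empty filling is nonzero in $\S(\bCP)$ (Theorem 1.3 and Section 6.6).
\end{itemize}
Consequently, the empty filling is nonzero in every manifold that embeds in a connected sum of copies of $\bCP$. Also, by choosing a bigraded functional on $\S(\bCP)$ that sends the empty filling to $1$, we get a bigraded map
\begin{equation}\label{eq:blowdown}
\pi:\S(W\#k\bCP)\to\S(W)
\end{equation}
which is the identity on fillings lying in $W$ away from the connected sum balls.

\subsection{The cabling formula}\label{sec:cabling}
Let $Z$ be obtained from $B^4$ by attaching $2$-handles along a framed link $K$, whose components are indexed by a finite set $U$. A \emph{coloring} is a function $m$ from $U$ to the even nonnegative integers, and $|m|=\sum m(v)$. Let $K(m)$ be the cable with $m(v)$ alternately oriented strands in the framing annulus of the component $v$.

For $s=(v,k)$ with $1\le k<m(v)$, let $K(e_s)$ be the result of inserting $e_k$ in the cable of $v$. It is isotopic to the split union of an unknot and $K(m-2v)$, where $m-2v$ denotes the coloring with $m(v)$ lowered by $2$. A saddle and a cap, respectively, give maps
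$$z_s:\KhR(K(e_s))\to\KhR(K(m)),\qquad c_s:\KhR(K(e_s))\to\KhR(K(m-2v)).$$

By \cite[Theorem 1.1]{MN}, the module $\S(Z;0)$ is the quotient of
\begin{equation}\label{eq:cables}
\bigoplus_m q^{-|m|}\KhR(K(m))
\end{equation}
by the relations $z_s(u)\sim c_s(u)$ and $b(u)\sim u$. Here $b$ runs over the orientation preserving braids of the strands in each cable. An element of $\KhR(K(m))$ corresponds to the filling that has the $0$-handle as its input ball and $|m|$ disks parallel to the cores of the $2$-handles.

\begin{lemma}\label{lem:braids}
If the empty filling is nonzero in $\S(Z)$, then the relations $b(u)\sim u$ follow from the relations $z_s(u)\sim c_s(u)$.
\end{lemma}

\begin{proof}
Let $N\subset\KhR(K(m))$ be the span of the elements $z_s(u\otimes 1)$, where $1\in\A$ labels the split unknot. These are equivalent to $c_s(u\otimes1)=0$. By \cite[Proposition 9]{GLW} (see also \cite[Section 3.2]{MN}), exchanging two adjacent strands acts on unoriented Khovanov homology by $\pm\id$ plus a map with image in $N$. The proof of that result takes place in a tubular neighborhood of one component, so it applies to links. Therefore $b$ acts by $\pm\id$ modulo $N$.

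If the sign were negative, all of $\KhR(K(m))$ would vanish in $\S(Z)$. This is impossible, because repeated application of the maps $u\mapsto z_s(u\otimes X)$ to $1\in\KhR(\emptyset)$ produces an element of $\KhR(K(m))$ that represents the empty filling.
\end{proof}

\section{The manifolds $R_T$}\label{sec:manifolds}

\subsection{Marked diagrams}
Let $\tau_n$ be the left-handed full twist of a flat ribbon containing $n$ strands. As a framed tangle, it is the left-handed full twist braid with a negative curl on each strand.

A \emph{marked diagram} consists of disjoint simple closed curves in the plane, together with disjoint transverse arcs called \emph{marks}. Each mark is either a \emph{dotted mark} or a \emph{twist mark}. We read this as a Kirby diagram. The curves are $2$-handles with the blackboard framing, a dotted mark stands for a dotted circle around the strands crossing it, and a twist mark stands for $\tau_n$ on those strands. A small circle around an endpoint of a dotted mark is a $0$-framed meridian of the dotted circle. We call it a \emph{tip}.

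\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1.05]
\draw[thick] (143:1) arc (143:487:1) -- (127:1.6) arc (127:52:1.6) -- (52:2.2) arc (52:398:2.2) -- (38:1.6) arc (398:143:1.6) -- cycle;
\draw[very thick,dotted] (270:0.7) -- (270:2.5);
\draw[very thick,dotted] (115:1.3) arc (115:155:1.3);
\draw[very thick,dotted] (28:1.9) arc (28:62:1.9);
\draw[gray] (155:1.3) circle (0.15);
\draw[gray] (28:1.9) circle (0.15);
\node at (270:0.45) {$y$};
\node at (105:1.3) {$x$};
\node at (70:1.9) {$x'$};
\node at (215:2.45) {$o$};
\begin{scope}[shift={(4,-0.9)}]
\draw[thick] (0,0) -- (2.6,0) -- (2.6,0.55) arc (0:180:0.65) arc (0:-180:0.2) arc (180:0:1.05) -- (3,0) -- (4,0);
\draw[ultra thick] (1.1,-0.25) -- (1.1,0.55);
\node at (1.1,-0.5) {$\tau$};
\draw[very thick,dotted] (1.95,0.95) -- (1.95,2);
\draw[gray] (1.95,2) circle (0.2);
\end{scope}
\end{tikzpicture}
\caption{The manifold $E$ (left) and a positive kink (right). The small gray circles are tips.}
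\label{fig:diagram}
\end{figure}

To define $E$, take three concentric circles. Join the first to the second by a band, and the second to the third by another band. The result is a simple closed curve $o$. Place dotted marks $x$ and $x'$ across the two bands, and a dotted mark $y$ across the three circles, as in Figure~\ref{fig:diagram}. Attaching $2$-handles along tips of $x$ and $x'$ erases these two marks. The curve $o$ is then isotopic to a round circle that cancels $y$, so the result is $B^4$.

To add a \emph{kink} to a curve, push out a finger and bring its end back alongside the curve. Place a twist mark across the end of the finger and the curve, and a dotted mark across the finger, as in Figure~\ref{fig:diagram}. The two strands at the twist mark are oppositely oriented, so they form a positive clasp and the framing is unchanged. This is the usual diagram of a positive self-plumbing \cite[Chapter 6]{GS}.

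Given a tree $T$, let $V$ be the rooted tree made of two copies of $T$ and a new root $o$, the parent of the two old roots. The \emph{height} of a vertex is its distance from $o$. We draw one curve for each vertex of $V$. The curve $o$ is as above, and its two children are tips of $x$ and $x'$. Each curve $v\neq o$ receives $a(v)$ kinks, and its children are tips of the dotted marks of these kinks.

Let $X_n$ be the handlebody given by the curves of height at most $n$ and the marks they meet. We insert collars, so that $X_n\subset\operatorname{int}X_{n+1}$, and set
$$R_T=\bigcup_n X_n.$$
This is the interior of the union of $E$ and two copies of $\CH_T$. A Casson handle embeds in the standard $2$-handle \cite{Casson}, and is homeomorphic to the open one \cite{Freedman}, relative to its attaching region. Hence $R_T$ embeds in $\R^4$ and is homeomorphic to $\R^4$.

Attaching ordinary $2$-handles along the tips at the top of a Casson tower turns it into an ordinary $2$-handle. Therefore
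\begin{equation}\label{eq:ball}
X_n\cup(\text{$2$-handles along the tips of height $n+1$})\cong B^4.
\end{equation}
In particular, $H_2(X_n)=0$.

\subsection{Approximation by $2$-handlebodies}
A subset $U\subseteq V$ is \emph{initial} if it contains all the ancestors of its elements. For a finite initial set $U$ and an integer $M\ge1$, let $K_U^M$ be the framed link obtained from the curves in $U$ by inserting one left-handed full twist at each twist mark, and $M$ of them at each dotted mark. Let $Z_U^M$ be the result of attaching $2$-handles to $B^4$ along $K_U^M$. If $U\subseteq U'$, then $K_U^M$ is a sublink of $K_{U'}^M$, and $Z_U^M\subseteq Z_{U'}^M$.

When $U$ consists of all vertices of height at most $n$, we write $Z_n^M$. Equivalently, $Z_n^M$ is obtained from $X_n$ by cancelling every $1$-handle with a new $2$-handle, attached along a $(-M)$-framed meridian of the dotted circle. The inclusions $X_n\subset Z_n^M$ are compatible with increasing $n$, up to isotopy.

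\begin{lemma}\label{lem:embed}
$(a)$ Each $Z_U^M$ embeds in a connected sum of copies of $\bCP$.

$(b)$ For each $n$ there is $M_0(n)$ such that, for all $M\ge M_0(n)$, the inclusion of $X_n$ extends to an embedding of $Z_n^M$ in $X_{n+1}\#k\bCP$ for some $k$.
\end{lemma}

\begin{proof}
$(a)$ Attach a $(-1)$-framed $2$-handle around each full twist. The result is a blow-up of the $2$-handlebody on the untwisted diagram. That diagram is a $0$-framed unlink, and its handlebody embeds in $S^4$.

$(b)$ The $2$-handles in \eqref{eq:ball} form a cobordism from $\del X_n$ to $S^3$. Turning it upside down shows that it is simply connected. Hence $\pi_1(\del X_n)$ is normally generated by the tips of height $n+1$. These bound immersed disks in $X_{n+1}\setminus\operatorname{int}X_n$, and therefore so does every loop in $\del X_n$.

Choose generically immersed disks there for the meridians of all the dotted circles of $X_n$. A transverse double point of either sign can be removed by a connected sum with $\bCP$, so after blowing up we have disjoint embedded disks. Each further blow-up at a point of a disk lowers the framing it induces by one. We can thus make all the framings equal to any sufficiently negative integer $-M$.
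\end{proof}

\section{Full twists}\label{sec:twists}

In this section $n$ is even. All complexes of flat tangles are bounded above, with finitely many summands in each degree. We will use the following standard consequence of homological perturbation. If such a complex is an iterated cone of pieces whose top degrees tend to $-\infty$, then the pieces can be replaced by homotopy equivalent ones with the same property, at the cost of changing the maps between them. In particular, contractible pieces can be discarded.

\subsection{Two projectors}
We recall Hogancamp's bar construction \cite{Hogancamp}. Let $C$ be a finite sum of shifted flat $(n,n)$-tangles, with a map $\epsilon:C\to\one$ of degree zero. Writing composition of tangles as a product, form the complex
$$P(C)=\bigl(\cdots\to C^3\to C^2\to C\to\one\bigr).$$
Here $\one$ is in homological degree $0$, and the differential on $C^r$ is the alternating sum of the $r$ ways to apply $\epsilon$.

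Suppose $Y$ is a flat tangle for which $\epsilon:CY\to Y$ has a section $\eta$. Then the maps
$$(-1)^r\id\otimes\,\eta:C^rY\to C^{r+1}Y$$
contract $P(C)Y$. The same holds with $Y$ on the other side. We use two cases, in which $\epsilon$ is given by saddles and $\eta$ by births of circles.

First, let $P_n=P\bigl(\bigoplus_k q\,e_k\bigr)$. It becomes contractible when composed with any flat tangle that has a turnback facing it. This is a model for the projector of Cooper and Krushkal \cite{CK}.

Second, let $Q_n=P\bigl(\bigoplus_\alpha q^{n/2}\alpha\bar\alpha\bigr)$, where $\alpha$ runs over the crossingless matchings of $n$ points and $\bar\alpha$ is the reflection of $\alpha$. It becomes contractible when composed with any flat tangle that has no through strands.

\subsection{The top of the twist complex}
The next lemma is a form of a theorem of Rozansky \cite{Rozansky}; see also \cite{Willis}. We include a proof of the version we need.

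\begin{lemma}\label{lem:twist}
For every $M\ge1$, the complex of $\tau_n^M$ is homotopy equivalent to a complex $\Theta$ of flat tangles, supported in homological degrees $\le0$, such that:
\begin{enumerate}
\item $\Theta^0=\bigoplus_\alpha q^{n/2}\alpha\bar\alpha$, and its inclusion corresponds to the saddle maps $q^{n/2}\alpha\bar\alpha\,\tau_n^M\to\tau_n^M$;
\item $\Theta^{-1}$ is a sum of terms $q^{n/2+r}\alpha\bar\beta$, where $\alpha,\beta$ are matchings and $r\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We claim that $Q_nY\tau_k^MY'$ is equivalent to a complex in degrees $\le-2$, for every even $k$ and all flat tangles $Y,Y'$ for which the product is defined. For $k=0$ this complex is contractible.

For $k\ge2$, the complex $\tau_k^M$ is an iterated cone of $\tau_k^MP_k$ and the terms $t^{1-r}q^r\,\tau_k^Me_{l_1}\cdots e_{l_r}$ with $r\ge1$. A turnback slides through a full twist by a framed isotopy, leaving a full twist on the remaining $k-2$ strands. Hence the latter terms are covered by induction on $k$. On the other hand, $P_k$ kills every resolution of the twist braid except the identity. By \eqref{eq:crossing}, the complex $\tau_k^MP_k$ is therefore equivalent to $t^{-Mk^2/2}P_k$, up to a quantum shift. Since $Mk^2/2\ge2$, the claim follows. In particular, $Q_n\tau_n^M$ can be taken to lie in degrees $\le-2$.

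Write $Q_n$ as the cone of $B\to\one$, where $B=(\cdots\to C^2\to C)$ and $C=\bigoplus_\alpha q^{n/2}\alpha\bar\alpha$. The diagram $\bar\alpha\beta$ has at most $n/2$ circles, with equality only if $\alpha=\beta$. After delooping, $C^2$ is thus a sum of terms $q^{n/2+r}\alpha\bar\beta$ with $r\ge0$. The terms with $r=0$ form the image of the births $\eta:C\to C^2$. The differential of $B$ sends the summand $(\id\otimes\,\eta)\eta(C)$ of $C^3$ isomorphically onto $\eta(C)$, so we can cancel these two summands.

Every term of $B$ has the form $\alpha\bar\beta$, and $\alpha\bar\beta\,\tau_n^M$ is isotopic to $\alpha\bar\beta$. Therefore $B\tau_n^M$ is equivalent to a complex in degrees $\le0$ whose top two terms are as in (1) and (2). The exact triangle $B\tau_n^M\to\tau_n^M\to Q_n\tau_n^M$ completes the proof.
\end{proof}

\section{The $2$-handlebodies in homological degree zero}\label{sec:top}

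Fix $M\geq 1$ and a finite initial set $U\subset V$, and write $K=K_U^M$ and $Z=Z_U^M$. The cable $K(m)$ is a planar diagram with a power of some $\tau_n$, $n$ even, at each mark. By Lemma~\ref{lem:twist}, it has no homology in positive degrees. Therefore
\begin{equation}\label{eq:nonpositive}
\S^{i,j}(Z;0)=0\quad\text{for } i>0.
\end{equation}

\subsection{Adding one coloring at a time}
Call a set $I$ of colorings \emph{closed} if $m\in I$ and $m(v)>0$ imply $m-2v\in I$. Let $\S_I$ be the quotient of
$$\bigoplus_{m\in I}q^{-|m|}\KhR^{0,*}(K(m))$$
by the relations $z_s(u)\sim c_s(u)$ for $m\in I$. By Lemmas~\ref{lem:braids} and \ref{lem:embed}$(a)$, taking all colorings gives $\S^{0,*}(Z;0)$.

Fix a coloring $m$, and choose a point on each curve $v$ away from the marks. Given a complex $Y$ of flat tangles, let $F(Y)$ be the Khovanov complex of $K(m)$ with $Y$ inserted in the cables at these points. Let $P$ consist of one copy of $P_{m(v)}$ for each $v$, and define graded vector spaces
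$$G^i(m)=q^{-|m|}H^i(F(P)).$$

\begin{lemma}\label{lem:exact}
If $I$ and $I'=I\sqcup\{m\}$ are closed, there is an exact sequence of graded vector spaces
$$G^{-1}(m)\to\S_I\to\S_{I'}\to G^0(m)\to0.$$
\end{lemma}

\begin{proof}
We omit quantum shifts. Write $P$ as the cone of $B\to\one$. Then $B^0=\bigoplus_s e_s$, and $B^{-1}$ is a sum of products $e_se_{s'}$. By Lemma~\ref{lem:twist}, the complex $F(Y)$ has no homology in positive degrees when $Y$ is flat. It follows that $H^1F(B)=0$, and that $H^0F(B)$ is the cokernel of the map
$$\delta:\bigoplus H^0F(e_se_{s'})\to\bigoplus_s H^0F(e_s).$$
On each summand, $\delta$ is up to sign the difference of two saddles, one removing $e_s$ and one removing $e_{s'}$. We also have an exact sequence
\begin{equation}\label{eq:les}
G^{-1}(m)\to H^0F(B)\xrightarrow{\ z\ }\KhR^{0,*}(K(m))\to G^0(m)\to0,
\end{equation}
where $z$ is induced by the maps $z_s$.

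The maps $c_s$ combine to give $c:\bigoplus_sH^0F(e_s)\to\S_I$. We claim that $c\delta=0$. There are three cases.

If $s=s'$, then $e_se_s$ is $e_s$ together with a small circle. The two saddles merge this circle into the same component of $K(e_s)$, at different points. They induce the same map on homology, because a dot can be moved along a component.

If $s$ and $s'$ are adjacent positions in one cable $v$, then inserting $e_se_{s'}$ gives $K(m-2v)$ with a zigzag in one strand. Either saddle splits off a circle, which is then capped. Both composites are the trace of an isotopy that straightens the zigzag within the framing annulus, so they agree.

In the remaining case, inserting $e_se_{s'}$ gives a smaller cable together with two split unknots. Either composite caps one unknot and applies a map $z$ to the other, with values in a coloring that belongs to $I$. By the relations in $\S_I$, both agree with capping the two unknots.

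Thus $c$ descends to $H^0F(B)$. By definition, $\S_{I'}$ is the pushout of $c$ and $z$. The lemma now follows from \eqref{eq:les}.
\end{proof}

\subsection{Counting circles}
We say that a coloring $m$ is \emph{admissible} if $m(v)\le2m(u)$ whenever $v$ is a child of $u$. Set
$$d(m)=m(o)+\sum_{v\ne o}(2a(v)-1)\,m(v).$$

\begin{lemma}\label{lem:count}
$(a)$ If $m$ is not admissible, then $G^0(m)=G^{-1}(m)=0$.

$(b)$ If $m$ is admissible, then $G^0(m)$ is finite dimensional, and $G^0(m)$ and $G^{-1}(m)$ vanish in quantum degrees less than $d(m)$.

$(c)$ If $m$ is admissible and takes only the values $0$ and $2$, then in quantum degree $d(m)$ we have $G^0(m)\cong\Q$ and $G^{-1}(m)=0$.
\end{lemma}

\begin{proof}
The case $m=0$ is clear, so assume $m\ne0$. The marks divide each curve $v$ into \emph{segments}. Insert further copies of $P_{m(v)}$ into $F(P)$, one at a time, until every segment carries one. This does not change the homology. Indeed, every term of the new copy other than $\one$ has a turnback. The turnback slides along the cable, through the full twists, until it meets an earlier copy and is killed.

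Next, replace the twists at each mark by the complex $\Theta$ from Lemma~\ref{lem:twist}. We get an iterated cone, with one piece for each choice of a summand of $\Theta$ at every mark. A piece contributes to homological degrees $0$ and $-1$ only if all the chosen summands lie in $\Theta^0$, except for at most one in $\Theta^{-1}$. Such a piece has a crossingless matching on each side of each mark. If one of these matchings joins two strands of the same segment, then it has a turnback next to a projector, and the piece is contractible.

The segments on one side of a mark have widths $(k,k)$ at a twist mark, and $(k,k,k)$ at $y$. At any other dotted mark they have widths $(k,k,l)$, where $l$ is the color of the child; we take $l=0$ if the child is not in $U$. In the first two cases, exactly one matching has no arc joining a segment to itself. In the third case there is no such matching if $l>2k$, and otherwise there is exactly one. It joins the first two segments by $k-l/2$ arcs, and each of them to the third by $l/2$ arcs. This proves $(a)$.

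Now let $m$ be admissible. Let $L$ be the collection of planar circles obtained by using these matchings at all marks and replacing each projector by $\one$. Let $\ell$ be the number of circles in $L$, and let $\sigma$ be half the total number of intersections between the strands and the marks. After discarding contractible pieces, our complex has the single term $q^\sigma\A^{\otimes\ell}$ in homological degree $0$. In degree $-1$ it has terms of two kinds:
$$q^{\sigma+r}\A^{\otimes\ell}\ \ (r\ge1)\qquad\text{and}\qquad q^{\sigma+1}\A^{\otimes(\ell\pm1)}.$$
The first kind comes from $\Theta^{-1}$. The second comes from a term $q\,e_k$ in one of the projectors, and the exponent is $\ell-1$ when the two strands involved lie on different circles of $L$.

All these terms lie in quantum degrees $\ge\sigma-\ell$. Suppose moreover that adjacent strands of each segment lie on different circles. Then in quantum degree $\sigma-\ell$ there is one generator in homological degree $0$ and none in degree $-1$.

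It remains to compute $\sigma-\ell$. The curve $o$ meets the marks $7$ times. A curve $v\ne o$ meets its parent's mark once, and the marks of each of its own kinks four times. Hence
$$\sigma=\tfrac72\,m(o)+\sum_{v\ne o}\bigl(2a(v)+\tfrac12\bigr)m(v).$$

To estimate $\ell$, we build $L$ one curve at a time, parents before children. Suppose first that only $o$ is present. The matchings at $x$ and $x'$ undo the two bands, leaving cables of three concentric circles. The matchings at $y$ turn these into $m(o)/2$ parallel copies of the boundary of a thickened theta graph. So we start with $\frac32m(o)$ circles.

Now add a curve $v$, with its children still absent. In each kink, the matchings at the twist mark split off a loop, and those at the dotted mark join it back; see Figure~\ref{fig:diagram}. Thus $v$ contributes a single cable of width $m(v)$, running from one side of its parent's mark to the other. The effect on $L$ is that of $m(v)/2$ nested band moves, each of which adds at most one circle. Therefore
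\begin{equation}\label{eq:circles}
\ell\le\tfrac32\,m(o)+\tfrac12\sum_{v\ne o}m(v).
\end{equation}
This gives $\sigma-\ell-|m|\ge d(m)$, which proves $(b)$.

Finally, suppose that all the nonzero colors equal $2$. Then $L$ is the boundary of a regular neighborhood of a planar graph. This graph is obtained from the theta graph by adding edges one at a time, each with both ends on the graph constructed so far. Every new edge adds one face, so \eqref{eq:circles} is an equality. The graph has no bridges, so the two strands along any edge lie on different circles. This proves $(c)$.
\end{proof}

\subsection{The first contribution of a new handle}
Define the \emph{weight} of a vertex of $V$ recursively by
$$w(o)=2,\qquad w(v)=w(u)+2(2a(v)-1)\quad\text{if $v$ is a child of $u$}.$$
Weights increase strictly along descending paths, so only finitely many vertices have weight below any given bound.

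\begin{proposition}\label{prop:step}
Each $\S^{0,j}(Z_U^M;0)$ is finite dimensional. Let $U\subsetneq U'$ be finite initial sets, let $D$ be the least weight in $U'\setminus U$, and let $N$ be the number of vertices of $U'\setminus U$ of weight $D$. Then the map
$$\S^{0,j}(Z_U^M;0)\to\S^{0,j}(Z_{U'}^M;0)$$
is an isomorphism for $j<D$. For $j=D$ it is injective, with cokernel of dimension $N$.
\end{proposition}

\begin{proof}
For the first statement, add the colorings of $U$ in order of increasing $|m|$. Since $d(m)\ge|m|$, Lemmas~\ref{lem:exact} and \ref{lem:count} show that only finitely many steps affect degree $j$. Each of them adds a finite dimensional space.

For the second statement, start with the closed set $I$ of colorings of $U'$ supported in $U$. Then $\S_I=\S^{0,*}(Z_U^M;0)$. Add the other colorings in order of increasing $|m|$. The non-admissible ones change nothing.

Let $m$ be admissible, with $m(v)>0$ for some $v\notin U$. Then $m\ge2$ on $v$ and on all its ancestors, so $d(m)\ge w(v)\ge D$. Equality holds throughout exactly when $w(v)=D$ and $m$ is equal to $2$ on $v$ and its ancestors and to $0$ elsewhere. There are $N$ such colorings. By Lemmas~\ref{lem:exact} and \ref{lem:count}, each of them changes nothing in degrees below $D$, and gives an injection with one-dimensional cokernel in degree $D$. All other colorings change nothing in degrees $\le D$.
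\end{proof}

\section{The open manifolds}\label{sec:proofs}

\subsection{Restoring the $1$-handles}
Since $H_2(X_n)=0$, the inclusions induce maps
$$\iota_n^M:\S(X_n)\to\S(Z_n^M;0),\qquad \kappa_n:\S(X_n)\to\S(R_T).$$
For $M\ge M_0(n)$, composing the embedding of Lemma~\ref{lem:embed}$(b)$ with the map \eqref{eq:blowdown} gives a bigraded map
\begin{equation}\label{eq:rho}
\rho_n^M:\S(Z_n^M;0)\to\S(R_T)\quad\text{with}\quad\rho_n^M\circ\iota_n^M=\kappa_n.
\end{equation}

\begin{lemma}\label{lem:onto}
For all $n$ and $M$, the map $\iota_n^M$ is surjective in homological degree $0$.
\end{lemma}

\begin{proof}
Let $H\subset X_n$ be the union of the $0$-handle and the $1$-handles. The $0$-handle $B_0$ of $Z_n^M$ is the union of $H$ and the new $2$-handles along the meridians.

By Lemma~\ref{lem:twist}, the group $\KhR^{0,*}(K(m))$ is spanned by images of maps $\KhR(\Sigma)$ of the following kind. The source of $\Sigma$ is a link $L_0$ obtained from $K(m)$ by inserting a tangle $\alpha\bar\alpha$ next to the twists at every dotted mark, and $\Sigma$ consists of saddles. A class $\KhR(\Sigma)(u)$ is represented by the filling made of a shrunken copy of $B_0$ labelled by $u$, the surface $\Sigma$ in a collar of $\del B_0$, and disks parallel to the cores of the $2$-handles of $X_n$.

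Both $L_0$ and $\Sigma$ stay away from the new $2$-handles. Furthermore, when viewed in $\del H$, the link $L_0$ does not run over any $1$-handle. It is therefore contained in a $3$-ball in $\del H$ that is disjoint from the attaching regions of the new $2$-handles. We can replace the input ball by a thickening of this $3$-ball. The whole filling then lies in $X_n$.
\end{proof}

\begin{proposition}\label{prop:compare}
Fix $j$, and choose $n$ so that all vertices of height greater than $n$ have weight greater than $j$. Then for all $M\ge M_0(n)$,
$$\S^{0,j}(R_T)\cong\S^{0,j}(Z_n^M;0).$$
\end{proposition}

\begin{proof}
We work in bidegree $(0,j)$. By Proposition~\ref{prop:step}, the map $\S(Z_n^{M'};0)\to\S(Z_{n'}^{M'};0)$ is an isomorphism for all $n'\ge n$ and all $M'\ge1$. In view of Lemma~\ref{lem:onto}, it suffices to show that $\kappa_n$ is surjective and has the same kernel as $\iota_n^M$.

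By \eqref{eq:rho}, we have $\ker\iota_n^M\subseteq\ker\kappa_n$. Conversely, an element of $\ker\kappa_n$ vanishes in some $\S(X_{n'})$. It then vanishes in $\S(Z_{n'}^M;0)$, and hence in $\S(Z_n^M;0)$.

For surjectivity, let $u\in\S(X_{n'})$ with $n'\ge n$, and take $M'\ge M_0(n')$. By Lemma~\ref{lem:onto} and the isomorphism above, some $u_0\in\S(X_n)$ has the same image as $u$ in $\S(Z_{n'}^{M'};0)$. Applying $\rho_{n'}^{M'}$ gives $\kappa_{n'}(u)=\kappa_n(u_0)$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:invariant}]
$(a)$ Vanishing for $i>0$ follows from \eqref{eq:nonpositive} and \eqref{eq:rho}. Finite dimensionality follows from Propositions~\ref{prop:step} and \ref{prop:compare}. For the first terms of $p_T$, apply Proposition~\ref{prop:step} with $U=\emptyset$. Then $Z_U^M=B^4$, $D=w(o)=2$ and $N=1$.

$(b)$ In $-X_{n+1}$, the cores of the self-plumbed handles of height $n+1$ have only negative double points. Blow these up. At each one, the two sheets meet the exceptional sphere with opposite signs, so the resulting embedded disks still induce the $0$-framing on the tips. By \eqref{eq:ball}, the inclusion of $-X_n$ in $(-X_{n+1})\#k\bCP$ factors through a $4$-ball. Applying \eqref{eq:blowdown}, we see that the image of $\S(-X_n)$ in $\S(-R_T)$ is spanned by the empty filling. That filling is nonzero, because $-R_T$ embeds in $S^4$.

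$(c)$ Let $V$ and $V'$ be the trees associated to $T$ and $T'$. Suppose that $U$ is a proper initial subset of both, containing $o$, and that each vertex of $U$ has the same number of children in $V$ and in $V'$. We can draw the two marked diagrams so that their parts indexed by $U$ agree. Let $D$ be the least weight in $V\setminus U$, and let $N$ be the number of vertices of $V\setminus U$ attaining it. Define $D'$ and $N'$ in the same way using $V'$. We claim that
\begin{equation}\label{eq:claim}
p_T=p_{T'}\quad\Longrightarrow\quad(D,N)=(D',N').
\end{equation}

By symmetry, assume $D\le D'$. Choose $n$ and then $M$ so that Proposition~\ref{prop:compare} applies to both trees with $j=D$. Let $U_n$ be the set of vertices of $U$ of height at most $n$, and put $\nu=\dim\S^{0,D}(Z_{U_n}^M;0)$. By Proposition~\ref{prop:step},
$$\dim\S^{0,D}(R_T)=\nu+N,\qquad
\dim\S^{0,D}(R_{T'})=\begin{cases}\nu+N'&\text{if }D'=D,\\ \nu&\text{if }D'>D.\end{cases}$$
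Since $N\ge1$, this proves \eqref{eq:claim}.

Suppose that $T$ is spherically symmetric, with sequence $(a_1,a_2,\dots)$, and that $T'$ is not isomorphic to $T$. Let $n\geq 1$ be the least height at which $V'$ has a vertex $v$ with $a(v)\ne a_n$. Take $U$ to be the set of vertices of height less than $n$. The trees $V$ and $V'$ have the same number of vertices of height $n$, and all their parents have the same weight. In $V$, every vertex of height $n$ has weight $D$. In $V'$, at least one has a different weight. Hence either $D'\ne D$, or $D'=D$ and $N'<N$. By \eqref{eq:claim}, we have $p_T\ne p_{T'}$.

Finally, suppose that $T$ is a proper subtree of $T'$ with the same root. Take $U$ to be the set of $v\in V$ such that $v$ and all its ancestors have the same number of children in $V$ as in $V'$. The vertices outside $U$ whose parents lie in $U$ are the same for the two trees, and the least weights outside $U$ are attained among them. Each has strictly more children in $V'$ than in $V$, and hence strictly greater weight. Thus $D'>D$, and again $p_T\ne p_{T'}$.
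\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:CH}]
Isomorphic trees give diffeomorphic manifolds. Conversely, by parts $(a)$ and $(b)$ of Theorem~\ref{thm:invariant}, any diffeomorphism $R_T\to R_{T'}$ preserves orientation. It therefore gives $p_T=p_{T'}$, and part $(c)$ applies. A diffeomorphism $\CH_T\to\CH_{T'}$ relative to the attaching regions extends, by the identity on $E$, to a diffeomorphism $R_T\to R_{T'}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sums}]
The end sum is exhausted by boundary connected sums of the compact pieces. By the tensor product formula and Theorem~\ref{thm:invariant}$(b)$,
$$\S\bigl(R_T\,\natural\,(-R_{T'})\bigr)\cong\S(R_T)\otimes\S(-R_{T'})\cong\S(R_T).$$
Likewise, the module of the oppositely oriented manifold is $\S(R_{T'})$. Now apply Theorem~\ref{thm:invariant}$(c)$.
\end{proof}

\end{document}
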